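\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[colorlinks=true,citecolor=black,linkcolor=red]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\LIP}{LIP}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\gap}{gap}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corol}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
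\newtheorem{defn}[equation]{Definition}

\title[Critical dimensions for pure PI unrectifiability]{Critical dimensions for pure PI unrectifiability and differentiability of Lipschitz functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every Banach lattice and every UMD space $Y$, we determine the dimensions $s$ in which an Ahlfors-David regular space can differentiate $Y$ valued Lipschitz maps without being PI rectifiable.
The range is $s>2$ for $\R$, $s>\max(2,q)$ for $\ell_q$ with $1<q<\infty$, and $s>3$ for $\ell_1$.
The lower bounds hold for general metric measure spaces and show that the examples of Bate and Wald are optimal.
The upper bounds come from a planar version of their construction, which allows non-superreflexive targets and completes the answer to a question of Schioppa.
We also construct a reflexive space of cotype $2$ for which there is no example in any dimension.
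\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}
A theorem of Cheeger \cite{Ch} extends Rademacher's theorem to \emph{PI spaces}, the complete metric measure spaces with a doubling measure and a Poincar\'e inequality.
Given a Banach space $Y$, a space on which Cheeger's conclusion holds for $Y$ valued Lipschitz maps is a \emph{$Y$-Lipschitz differentiability space} ($Y$-LDS, or LDS if $Y=\R$).
Cheeger and Kleiner \cite{CK1} showed that a PI space is a $Y$-LDS for every $Y$ with the Radon-Nikodym property (RNP).
Conversely, by Bate-Li \cite{BL} and Eriksson-Bique \cite{EB}, a space that is a $Y$-LDS for all such $Y$ is \emph{PI rectifiable}: almost all of it is covered by countably many pieces of PI spaces.

For a single target this converse can fail.
Schioppa \cite{Sch} constructed a purely PI unrectifiable $\ell_2$-LDS, and asked how $\ell_1$ valued and $\ell_2$ valued differentiability compare.
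Bate and Wald \cite[Theorem 1.1]{BW} found an $s$-Ahlfors-David regular ($s$-ADR) example for each $s>2$, a \emph{shortcut Laakso space}.
It is a $Y$-LDS when $Y$ is $q$-uniformly convex with $q<s$, and it is not when $Y=\ell_q$ with $q>s$ or when $Y$ is non-superreflexive.
They also show that their spaces are not LDS for $1<s<2$.

These negative results concern one family of spaces, and so several questions remain.
Is the restriction $s>2$ a feature of the construction, or of differentiability itself?
What happens when $q=s$?
Is superreflexivity necessary?
More generally, \cite{BW} asks which targets admit a purely PI unrectifiable example; see also the discussion in \cite{CES}.

We answer the first three questions, and we answer the last, dimension by dimension, for the classical Banach spaces.
Set $q_Y:=\inf\{q\geq 2\colon Y\text{ has cotype }q\}\in[2,\infty]$ and
\[
s(Y):=\begin{cases} q_Y & \text{if $Y$ has non-trivial type},\\ \max(3,q_Y)&\text{otherwise}.\end{cases}
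\]
\begin{thm}\label{thm:main}
Let $Y\neq0$ be a Banach lattice or a UMD space, and let $0<s<\infty$.
The following are equivalent:
\begin{enumerate}[(i)]
\item there is an $s$-ADR $Y$-LDS which is not PI rectifiable;
\item there is a compact, purely PI unrectifiable, $s$-ADR $Y$-LDS;
\item $Y$ has RNP and $s>s(Y)$.
\end{enumerate}
For each $s>2$, a single space serves in \textup{(ii)} for all $Y$ as in \textup{(iii)}.
\end{thm}
The theorem covers every space with an unconditional basis, and gives
\[
s(\R)=2,\qquad s(\ell_q)=\max(2,q)\quad(1<q<\infty),\qquad s(\ell_1)=3.
\]
Bate and Wald proved that an $\ell_2$-LDS need not be an $\ell_1$-LDS.
The following completes the answer to \cite[(Q2)]{Sch}.
\begin{corol}\label{corol:l1}
Every $\ell_1$-LDS is an $\ell_2$-LDS, and there are purely PI unrectifiable $\ell_1$-LDS.
\end{corol}

\subsection{Differentiability implies PI rectifiability in low dimensions}
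The lower bounds need neither Ahlfors-David regularity nor any assumption on the structure of $Y$.
We say that $\mu$ has \emph{growth at most $s$} if for $\mu$-a.e.\ $x$ there is $C_x$ such that
\[
\limsup_{r\to0}\frac{\mu(B(x,\lambda r))}{\mu(B(x,r))}\leq C_x\lambda^s,\qquad \lambda\geq1.
\]
\begin{thm}\label{thm:rigidity}
Let $Y\neq 0$ be a Banach space and let $(X,d,\mu)$ be a $Y$-LDS with growth at most $s<\infty$.
Then $X$ is PI rectifiable in each of the following cases:
\begin{enumerate}[(i)]
\item $s\leq q_Y$, and in particular whenever $s\leq2$;
\item $s\leq3$ and $Y$ has trivial type;
\item $X$ has analytic dimension $1$, and there is $q>\max(2,s)$ such that $Y$ has no $q$-uniformly convex renorming.
\end{enumerate}
\end{thm}
Thus, in dimension at most $2$, real valued differentiability already forces PI rectifiability.
Point (i) also settles the cases $s=2$ and $Y=\ell_s$ for shortcut Laakso spaces.
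By (iii) and \cite{BW}, a purely PI unrectifiable $Y$-LDS of analytic dimension $1$ exists if and only if $Y$ is superreflexive.

As in \cite{BL}, we turn a failure of connectivity into bump functions that oscillate at a definite rate but have small derivative.
There, the bumps are summed in $\ell_\infty^n$.
For other targets the growth of the derivative of the sum must be controlled, which we do by a minimisation argument (Proposition \ref{prop:potential}).
The exponent $3$ arises because, in $L^1$, a bump can be confined to a thin slab at no cost, which saves one dimension.

\subsection{Shortcut Laakso squares}
By Theorem \ref{thm:rigidity}(iii), an example for $\ell_1$ has analytic dimension at least $2$.
We obtain one by gluing tori along grid lines, in the way that Laakso \cite{La} glues intervals at points, and then adding shortcuts as in \cite{LLR,BW}.
\begin{thm}\label{thm:existence}
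Let $2<s<\infty$.
There is a compact, purely PI unrectifiable, $s$-ADR space of analytic dimension $2$ which is a $Y$-LDS in each of the following cases:
\begin{enumerate}[(i)]
\item $Y$ is $q$-uniformly convex for some $q<s$;
\item $s>3$, and $Y$ has RNP and embeds isomorphically in a Banach lattice of cotype $q<s$.
\end{enumerate}
\end{thm}
Similar square complexes were used by Lee and Sidiropoulos \cite{LS} to bound distortion in $L^1$ from below.
The principle behind their work, that efficient cuts are nearly flat, goes back to \cite{CK2} and also underlies Lemma \ref{lemma:scalar}.
Shortcuts require an estimate at prescribed points rather than on average, and we need it with the sharp exponent in a general lattice.
This is Lemma \ref{lemma:local}.

\subsection{General targets}
By the above, a Banach lattice admits a purely PI unrectifiable example if and only if it has RNP and finite cotype.
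It is natural to expect the same for all Banach spaces, but this is false.
\begin{thm}\label{thm:cotype}
There is a reflexive Banach space $Y$ of cotype $2$ such that every $Y$-LDS is PI rectifiable.
\end{thm}
We do not have a characterisation that is valid for all Banach spaces.
In analytic dimension $1$, only one case is undecided: that in which $s$ exceeds $q_Y$ and equals the infimum of the convexity exponents of renormings of $Y$.
Finally, it is asked in \cite{CES} whether every LDS is an $\ell_2$-LDS; Theorem \ref{thm:rigidity} gives this only for growth at most $2$.

\section{Preliminaries}\label{sec:prelim}
\subsection{General notation}
A metric measure space is a separable metric space with a non-zero Radon measure, regarded as an outer measure.
Balls are closed.
The space is $s$-ADR if $\mu(B(x,r))\sim r^s$ for all $x$ and $0<r<\diam X$.
Normed spaces are real, $|\cdot|$ is the Euclidean norm, and $[M]:=\{1,\dots,M\}$.
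A map into a normed space has \emph{finite rank} if its image spans a finite dimensional subspace.
We write $\LIP(f)$ for the Lipschitz constant, and
\[
\Lip(f;x):=\limsup_{y\to x}\frac{\|f(y)-f(x)\|}{d(x,y)},\qquad
f^\sharp(x):=\sup_{y\neq x}\frac{\|f(y)-f(x)\|}{d(x,y)}.
\]

\subsection{Lipschitz differentiability spaces}
A space is a $Y$-LDS if almost all of it is covered by countably many measurable sets $U$, each with a Lipschitz \emph{chart} $\varphi\colon X\to\R^n$, such that the following holds.
For every Lipschitz $f\colon X\to Y$ and a.e.\ $x\in U$, there is a unique linear map $d_xf\colon\R^n\to Y$ with $\Lip(f-d_xf\circ\varphi;x)=0$.
The integer $n$ is the \emph{analytic dimension} of $U$.
The next facts can be found in \cite[Section 2]{BW} and \cite{BS}, and rest on \cite{Ba,BL,BEBS}.
\begin{lemma}\label{lemma:LDS}
Let $Y\neq0$ and let $(X,d,\mu)$ be a $Y$-LDS.
\begin{enumerate}[(i)]
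\item $X$ is an LDS, the charts do not depend on the target, and every measurable subset is a $Y$-LDS with the restricted charts.
If $Y$ fails RNP, or if the analytic dimension is $0$, then a.e.\ point is isolated.
\item For measurable $E\subseteq X$ and a.e.\ $x\in E$ we have $d(y,E)=o(d(x,y))$ as $y\to x$.
Moreover, $\limsup_{r\to0}\mu(B(x,2r))/\mu(B(x,r))<\infty$ for a.e.\ $x$.
\item If $\mu(X)<\infty$, $f_j\to f$ pointwise and $\sup_j\LIP(f_j)<\infty$, where $f_j\colon X\to Y$, then
$\int\Lip(f;\cdot)\dd\mu\leq\liminf_j\int\Lip(f_j;\cdot)\dd\mu$.
\end{enumerate}
\end{lemma}
By (ii), $\Lip(f|_E;\cdot)=\Lip(f;\cdot)$ a.e.\ on $E$ for Lipschitz $f$.
Hence two Lipschitz maps have the same differential a.e.\ on the set where they agree.
Also by (ii), the Vitali covering and Lebesgue differentiation theorems hold \cite[Section 3.4]{HKST}.

\subsection{PI rectifiability}
A space is \emph{PI rectifiable} if almost all of it is covered by countably many measurable sets, each of which biLipschitz embeds in a PI space so that $\mu$ is pushed to an absolutely continuous measure.
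It is \emph{purely PI unrectifiable} if no subset of positive measure is PI rectifiable.

A \emph{curve fragment} is a continuous map $\gamma$ from a compact subset of $\R$ to $X$ with finite variation $\var\gamma$.
We set $\gap\gamma:=\sum d(\gamma(a),\gamma(b))$, summing over the bounded complementary intervals $(a,b)$ of the domain.
A pair $(x,y)$ with $r:=d(x,y)>0$ is \emph{$(C,\delta,\epsilon)$-connected} if the following holds.
For every measurable $E$ with $\mu(E\cap B(x,Cr))<\epsilon\mu(B(x,Cr))$, there is a curve fragment from $x$ to $y$ with $\var\gamma\leq Cr$ and $\gap\gamma<\delta r$ which avoids $E$ except at its endpoints.
\begin{thm}[\cite{CK1,BL,EB}, as stated in {\cite[Section 2]{BW}}]\label{thm:connected}
For an LDS $X$, the following are equivalent:
\begin{itemize}
\item $X$ is PI rectifiable;
\item $X$ is a $Y$-LDS for every $Y$ with RNP;
\item for every $\delta\in(0,1)$ and a.e.\ $x$, there are $C\geq1$ and $\epsilon\in(0,1)$ such that $(x,y)$ is $(C,\delta,\epsilon)$-connected for all $y\neq x$ sufficiently close to $x$.
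\end{itemize}
\end{thm}

\subsection{Metric spaces with shortcuts}
Following \cite[Section 3]{BW}, let $\delta_k\to0$ and let $\calJ_k$ be non-empty families of disjoint two-point subsets of $X$.
They are \emph{shortcuts} if, for some $b>0$:
\begin{itemize}
\item $\diam S\sim\delta_k$ for $S\in\calJ_k$, and $d(x,\bigcup\calJ_k)\lesssim\delta_k$ for $x\in X$;
\item $d(S,S')\geq b\delta_k$ for distinct $S\in\calJ_i$ and $S'\in\calJ_k$ with $i\leq k$;
\item $d(x,y)\leq d(x,z)+d(w,y)$ whenever $z,w\in S\in\calJ_k$ and $d(x,S),d(y,S)\geq b\delta_k$.
\end{itemize}
Set $\calJ:=\bigcup_k\calJ_k$.
Given $(\eta_k)\subseteq(0,1]$, let $d_\eta$ be the largest pseudo-distance with $d_\eta\leq d$ and $d_\eta\leq\eta_kd$ on each $S\in\calJ_k$.
\begin{thm}[{\cite[Sections 3--5]{BW}}]\label{thm:BW}
Let $(X,d,\mu)$ be a compact $s$-ADR space with shortcuts, and suppose that $\eta_k\to0$ and $\sum_k\eta_k^s=\infty$.
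Then $(X,d_\eta,\mu)$ is a compact, purely PI unrectifiable, $s$-ADR metric measure space.

Suppose also that $(X,d,\mu)$ is a $Y$-LDS with a global chart that is constant on each shortcut, and that $\sum_{S\in\calJ}(\diam f(S))^s<\infty$ for every Lipschitz $f\colon(X,d)\to Y$.
Then $(X,d_\eta,\mu)$ is a $Y$-LDS with the same chart.
\end{thm}

\subsection{Banach spaces}\label{subsec:Banach}
We call a normed space $Z$ \emph{representable} in $Y$ if its finite dimensional subspaces embed linearly in $Y$ with uniformly bounded distortion.
A space is \emph{$q$-uniformly convex}, $2\leq q<\infty$, if there is $c>0$ with
\begin{equation}\label{eq:UC}
\left\|\tfrac{x+y}2\right\|^q+c\|x-y\|^q\leq\tfrac12\|x\|^q+\tfrac12\|y\|^q
\end{equation}
for all $x,y$.
It is then $q'$-uniformly convex for all $q'>q$.
We use the following classical results.
\begin{enumerate}[(B1)]
\item If $\dim Y=\infty$, then $\ell_{q_Y}$ is representable in $Y$.
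If $Y$ has trivial type, then $L^1[0,1]$ is representable in $Y$ \cite{MP}.
\item If $\sum_k\E\|f_k-f_{k-1}\|^q\lesssim\sup_k\E\|f_k\|^q$ for all finite dyadic martingales in $Y$, where $2\leq q<\infty$, then $Y$ has a $q$-uniformly convex renorming \cite{Pi1}.
\item A UMD space, or a Banach lattice of non-trivial type, has a $q$-uniformly convex renorming for every $q>q_Y$.
See \cite[Section 4.3]{HNVW} with (B2), and \cite[1.f.1, 1.f.9]{LT}.
\item If $Y$ is a Banach lattice and $q>q_Y$, then $Y$ has an equivalent lattice norm which is $q$-concave with constant $1$ \cite[1.d.8, 1.f.9]{LT}.
For this norm,
\begin{equation}\label{eq:monotone}
\|x+y\|^q\geq\|(x^q+y^q)^{1/q}\|^q\geq\|x\|^q+\|y\|^q,\qquad x,y\geq0.
\end{equation}
\end{enumerate}

\section{Non-differentiable Lipschitz maps}\label{sec:nondiff}
The main result of this section is Proposition \ref{prop:potential}.
It reduces the construction of a non-differentiable map to the perturbation of a linear map inside a single ball.

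\begin{defn}\label{defn:reduced}
An LDS $(X,d,\mu)$ is \emph{reduced, with exponent $s$}, if it is compact, $\mu(X)=1$, and it has a $1$-Lipschitz global chart $\varphi\colon X\to\R^n$ with $n\geq1$ and $|\varphi|\leq1$, such that, for some $\Lambda\geq1$ and a.e.\ $x$,
\[
\Lip(\langle v,\varphi\rangle;x)\geq\frac{|v|}\Lambda\quad(v\in\R^n),\qquad
\limsup_{r\to0}\frac{\mu(B(x,\lambda r))}{\mu(B(x,r))}\leq\Lambda\lambda^s\quad(\lambda\geq1).
\]
\end{defn}
By Lemma \ref{lemma:LDS}, an LDS is, apart from a null set and its isolated points, a countable union of compact sets that become reduced after the measure and the chart are rescaled.
If $\mu$ has growth at most $s$, these sets can all be taken with exponent $s$.
In this section and the next, $X$ is reduced.
Note that $\Lip(f;x)\leq\|d_xf\|\leq\Lambda\Lip(f;x)$ a.e.\ for every Lipschitz map $f$ of finite rank.

The first lemma is a version of the summation over separated scales used in \cite{BS,Ba,BL}.
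\begin{lemma}\label{lemma:gluing}
Let $Z$ be representable in $Y$, let $K\subseteq X$ be measurable with $\mu(K)>0$, and let $0<c\leq L$.
Suppose that for every $\epsilon>0$ there is a Lipschitz $f\colon X\to Z$ of finite rank, with $\|f\|_\infty\leq\epsilon$, such that
\[
\Lip(f;x)\leq\epsilon\qquad\text{and}\qquad c\leq f^\sharp(x)\leq L
\]
for all $x\in K$ outside a set of measure at most $\epsilon$.
Then $X$ is not a $Y$-LDS.
\end{lemma}
\begin{proof}
After changing $c$ and $L$, we may assume that $Z=Y$.
Set $\tau_k:=2^{-k}c/20$ and $r_0:=1$.
Given $r_{k-1}$, choose $f_k$ with $\epsilon\leq\tau_kr_{k-1}$ small, and then choose $r_k\leq r_{k-1}/2$ small.
This gives measurable sets $K_k\subseteq K$ with $\mu(K\setminus K_k)\leq2^{-k-1}\mu(K)$ such that, for $x\in K_k$, we have $c\leq f_k^\sharp(x)\leq L$ and
\[
\|f_k(y)-f_k(x)\|\leq2\tau_kd(x,y)\qquad\text{unless } r_k<d(x,y)<r_{k-1}.
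\]
The set $E:=\bigcap_kK_k$ has positive measure, and $F_k:=\sum_{j\leq k}f_j$ converges uniformly to a map $F$.
The intervals $(r_k,r_{k-1})$ are disjoint.
Hence, on $E$, we have $F_k^\sharp,F^\sharp\leq L+c$ and $\Lip(F_k;\cdot)\leq c/10$.

For $x\in E$, pick $y_k\neq x$ with $\|f_k(y_k)-f_k(x)\|\geq\frac9{10}c\,d(x,y_k)$.
Then $r_k<d(x,y_k)<r_{k-1}$, and so $\|F(y_k)-F(x)\|\geq\frac45c\,d(x,y_k)$.
For a.e.\ $x\in E$ there are $y_k'\in E$ with $d(y_k,y_k')=o(d(x,y_k))$.
Since $F^\sharp(y_k')\leq L+c$, it follows that $\Lip(F|_E;x)\geq\frac45c$.
Thus Lemma \ref{lemma:LDS}(iii) fails on $E$, and $X$ is not a $Y$-LDS.
\end{proof}

\begin{prop}\label{prop:lp}
If $\ell_p$, $1\leq p<\infty$, is representable in $Y$, then every $Y$-LDS is an $\ell_p$-LDS.
\end{prop}
\begin{proof}
By Lemma \ref{lemma:LDS}(ii), it is enough to consider a reduced $Y$-LDS $X$.
Let $f=(f_m)\colon X\to\ell_p$ be $1$-Lipschitz, and let $P_N$ be the projection onto the first $N$ coordinates.
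Since $\|d_x(P_Nf)\|\leq\Lambda$, the formula $D_x:=(d_xf_m)_m$ defines a linear map $\R^n\to\ell_p$ for a.e.\ $x$, and $\|D_x-P_ND_x\|\to0$.
Moreover,
\[
\Lip(f-D_x\circ\varphi;x)\leq\Lip(f-P_Nf;x)+\|D_x-P_ND_x\|.
\]
If $f$ is not differentiable a.e., there are therefore $c>0$ and a set $K$ of positive measure on which $\Lip(f-P_Nf;\cdot)>c$ for all $N$.
By compactness, $\|f-P_Nf\|_\infty\to0$.
Taking $N$ large and then $N'$ large, the maps $(P_{N'}-P_N)f$ satisfy the hypothesis of Lemma \ref{lemma:gluing} with $L=1$, a contradiction.
\end{proof}

Now fix a normed space $Z$, a constant $c\in(0,1)$ and a set $X_0\subseteq X$, not necessarily measurable, with $\mu(X_0)>0$.
For a ball $B$ and a Lipschitz map $g$, set
\[
W(g,B):=\{z\in B\colon\|g(y)-g(z)\|>2c\,d(y,z)\text{ for some }y\in B\}.
\]
\begin{defn}\label{defn:potential}
An \emph{$\epsilon$-potential} is a Lipschitz function $\Phi\colon L(\R^n,Z)\to[0,1]$, with $\inf\Phi<\epsilon$ and $\Phi(A)=1$ for $\|A\|\geq\epsilon$, for which there is $\kappa>0$ with the following property.
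Whenever $\Phi(A)<1$ and $x\in X_0$, there are arbitrarily small $r>0$ and $1$-Lipschitz maps $g\colon X\to Z$ of finite rank, vanishing outside $B:=B(x,r)$, such that $\|g\|_\infty\leq r$ and
\begin{equation}\label{eq:potential}
\int_B\big(\Phi(A+dg)-\Phi(A)\big)\dd\mu\leq\epsilon\mu(W(g,B))-\kappa\mu(B).
\end{equation}
\end{defn}
\begin{prop}\label{prop:potential}
If $Z$ is representable in $Y$ and there is an $\epsilon$-potential for every small $\epsilon>0$, then $X$ is not a $Y$-LDS.
\end{prop}
\begin{proof}
Let $K\supseteq X_0$ be Borel with $\mu(K)=\mu(X_0)$, so that $\mu(E\cap X_0)=\mu(E)$ for measurable $E\subseteq K$.
Fix $\epsilon<c$ and an $\epsilon$-potential $\Phi$.
Let $\calF$ be the set of Lipschitz maps $f\colon X\to Z$ of finite rank with $\|f\|_\infty<\epsilon$.
For $f\in\calF$, define
\begin{gather*}
G(f):=\{x\in K\colon f^\sharp(x)<3,\ \Phi(d_xf)<1\},\qquad D(f):=\{x\in K\colon f^\sharp(x)>c\},\\
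I(f):=\int_KI_f\dd\mu,\qquad I_f:=\Phi(df)\mathbf 1_{G(f)}+\mathbf 1_{K\setminus G(f)}-\epsilon\mathbf 1_{D(f)}.
\end{gather*}
We claim that
\begin{equation}\label{eq:descent}
\inf_{\calF}I\leq I(f)-\kappa\mu(U),\qquad\text{where } U:=G(f)\setminus D(f).
\end{equation}

Let $\rho>0$.
By the Vitali and Lebesgue theorems, there are finitely many disjoint balls $B_i$ of radius at most $\rho$, centred at points $x_i\in X_0\cap U$, with the following properties.
They cover all of $U$ except a set of measure $\rho$.
With $A_i:=d_{x_i}f$, they satisfy $\mu(B_i\setminus U)\leq\rho\mu(B_i)$ and $\fint_{B_i}\|df-A_i\|\dd\mu\leq\rho$.
Finally, each $B_i$ carries a map $g_i$ as in Definition \ref{defn:potential} for $A_i$.
The sum $g:=\sum_ig_i$ is $2$-Lipschitz and $\|g\|_\infty\leq\rho$, so $f+g\in\calF$ for small $\rho$.

For $x\in G(f)$ we have $\Lip(f;x)<\epsilon<c$.
Hence there is $r_x>0$ such that $\|f(y)-f(x)\|\leq c\,d(x,y)$ on $B(x,r_x)$, and
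\[
(f+g)^\sharp(x)\leq\max\{c+2,\ f^\sharp(x)+2\rho/r_x\}.
\]
It follows that the next three statements hold outside a set whose measure tends to $0$ with $\rho$:
\begin{itemize}
\item $(f+g)^\sharp<3$ on $G(f)$;
\item $D(f)\subseteq D(f+g)$, as $g$ is uniformly small;
\item $G(f)\cap W(g_i,B_i)\subseteq D(f+g)$, as $B_i\subseteq B(x,r_x)$ if $x\in B_i$ and $2\rho\leq r_x$.
\end{itemize}
Away from this set, we have a.e.\ that $I_{f+g}\leq I_f$ on $K\setminus\bigcup_iB_i$, and that
\[
I_{f+g}-I_f\leq\Phi(df+dg_i)-\Phi(df)-\epsilon\mathbf 1_{W(g_i,B_i)}\qquad\text{on }U\cap B_i.
\]
All the integrands are bounded and $\Phi$ is Lipschitz.
So replacing $df$ by $A_i$ and $U\cap B_i$ by $B_i$ causes an error $O(\rho)\mu(B_i)$.
Now \eqref{eq:potential} gives $I(f+g)\leq I(f)-\kappa\mu(U)+o(1)$ as $\rho\to0$, proving \eqref{eq:descent}.

If $\Phi(A)<\epsilon$, then $A\circ\varphi\in\calF$ and $I(A\circ\varphi)<\epsilon$.
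We may thus choose $f\in\calF$ with $I(f)\leq\min\{\epsilon,\inf I+\kappa\epsilon\}$.
Then $\mu(K\setminus G(f))\leq2\epsilon$ and, by \eqref{eq:descent}, $\mu(U)\leq\epsilon$.
On $G(f)\cap D(f)$ we have $c<f^\sharp<3$ and $\Lip(f;\cdot)<\epsilon$, so Lemma \ref{lemma:gluing} applies.
\end{proof}

\section{Lipschitz differentiability and PI rectifiability}\label{sec:rigidity}
In this section we prove Theorem \ref{thm:rigidity}.
We may assume that $X$ is reduced, with exponent $s$, and we suppose that it is not PI rectifiable.
By Proposition \ref{prop:potential}, it suffices to construct potentials for some $Z$ representable in $Y$.
Implicit constants may depend on $X$, $s$ and $q$.

\subsection{Bump functions}
The function $u$ in the next proof is a discrete form of the one used in \cite{BL,EB}.
\begin{lemma}\label{lemma:bump}
There are $c,c_0\in(0,1)$ and $X_0\subseteq X$ with $\mu(X_0)>0$ such that the following holds.
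Let $x\in X_0$, $R\geq2$ and $\tau>0$.
Let $\chi\colon[0,\infty)\to[0,1]$ be $1$-Lipschitz, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[R,\infty)$.
Then there are arbitrarily small $r>0$ and $1$-Lipschitz functions $\psi\colon X\to[0,r]$, vanishing outside $B(x,Rr)$, such that:
\begin{enumerate}[(i)]
\item $\mu(W(\psi,B(x,r)))\geq c_0\mu(B(x,r))$;
\item $\Lip(\psi;z)\leq\max\{\Lip(\chi;d(x,z)/r),\zeta(z)\}$ for some measurable $\zeta\colon X\to[0,1]$ with $\int_{B(x,Rr)}\zeta\dd\mu\leq\tau\mu(B(x,r))$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Theorem \ref{thm:connected}, there are $\delta\in(0,1/2)$ and $X_0$ with $\mu(X_0)>0$ with the following property.
For $x\in X_0$, $C\geq1$ and $\epsilon\in(0,1)$, there are points $y\neq x$ arbitrarily close to $x$ such that $(x,y)$ is not $(C,2\delta,\epsilon)$-connected.
We may assume that the bounds in Definition \ref{defn:reduced} hold on $X_0$.
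Take $C\geq R$, such a point $y$, and a set $E$ for which connectivity fails.
Set $r:=d(x,y)$, and choose a compact $F\subseteq B(x,Cr)\setminus E$ with $\mu(B(x,Cr)\setminus F)<\epsilon\mu(B(x,Cr))$.

For $m\in\N$, call a step from $z$ to $z'$ \emph{cheap} if $z,z'\in F$ and $d(z,z')\leq1/m$.
Give it cost $d(z,z')/C$ if it is cheap, and $d(z,z')$ otherwise.
Let $d_m$ be the infimal cost of finite chains.
We claim that $d_m(x,y)\geq\delta r$ for some $m$.

Suppose not, and embed $X$ isometrically in a Banach space.
For each $m$ there is a polygonal path $\gamma_m$ on $[0,1]$ from $x$ to $y$, with constant speed $v_m\leq Cr$, whose non-cheap steps have total length at most $\delta r$.
These paths lie in the closed convex hull of $X$, which is compact.
So, along a subsequence, $\gamma_m\to\gamma$ uniformly and $v_m\to v$.
Let $T:=\gamma^{-1}(F\cup\{x,y\})$.
If $t\notin T$, then $\gamma_m(t)$ is not on a cheap step for large $m$.
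By Fatou's lemma, $v\,|[0,1]\setminus T|\leq\delta r$.
Thus $\gamma|_T$ has variation at most $Cr$ and gap at most $\delta r$.
Restricting it to the times between its last visit to $x$ and its next visit to $y$ contradicts the choice of $E$.

For $m$ as in the claim, $u:=(\delta r-d_m(x,\cdot))^+$ is $1$-Lipschitz, with $u(x)=\delta r$ and $u(y)=0$.
Moreover, $\zeta:=\Lip(u;\cdot)\leq1/C$ a.e.\ on $F$.
For small $r$ we therefore have
\[
\int_{B(x,Rr)}\zeta\dd\mu\leq2\Lambda(R^s/C+\epsilon C^s)\mu(B(x,r)).
\]
This is at most $\tau\mu(B(x,r))$ if $C$ is large and then $\epsilon$ is small.
Set $\psi:=\min\{u,r\chi(d(x,\cdot)/r)\}$, which satisfies (ii).
For $z\in B(x,\delta r/4)$ we have $\psi(z)-\psi(y)\geq\frac34\delta r\geq\frac35\delta\,d(y,z)$.
So (i) holds with $c:=\delta/4$ and $c_0:=(\delta/4)^s/2\Lambda$.
\end{proof}

From now on we use these $c$ and $X_0$, and write $B:=B(x,Rr)$.
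Suppose that $g\colon X\to Z$ is $1$-Lipschitz and of finite rank, that $\|g\|\leq\psi$, and that $\|g(y)-g(z)\|=|\psi(y)-\psi(z)|$ for $y,z\in B(x,r)$.
If $r$ is small and
\begin{equation}\label{eq:goal}
\int_B\big(\Phi(A+dg)-\Phi(A)\big)\dd\mu\leq\tfrac12c_0\epsilon\,\mu(B(x,r)),
\end{equation}
then \eqref{eq:potential} holds for $B$ with $\kappa=c_0\epsilon/(4\Lambda R^s)$.
Thus it is enough to establish \eqref{eq:goal} with $R$ independent of $A$ and $x$.

We use two choices of $\chi$.
The \emph{logarithmic} one has $R=2^J$, $J\geq2$, and $\chi(t)=1-\log t/\log R$ on $[1,R]$.
For $q\geq1$ it gives
\begin{equation}\label{eq:log}
|d\psi|^q\lesssim\zeta+\sum_{j=1}^J(J2^j)^{-q}\mathbf 1_{B(x,2^jr)}.
\end{equation}
The \emph{linear} one depends on $\lambda\in(0,1)$, has $R=1+\Lambda/\lambda$, and is affine on $[1,R]$.
It gives
\begin{equation}\label{eq:linear}
\mu(\{z\in B\colon|d_z\psi|>\lambda\})\leq\Lambda\tau\lambda^{-1}\mu(B(x,r)).
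\end{equation}

\subsection{Cotype}
For shortcut Laakso spaces with $s<2$ or $s<q$, related maps are constructed in \cite{BW}.
The logarithmic choice of $\chi$ is what gives the endpoints.
\begin{proof}[Proof of Theorem \ref{thm:rigidity}(i)]
Let $q\geq\max(2,s)$.
By \eqref{eq:log}, for small $r$,
\begin{equation}\label{eq:capacity}
\int_B|d\psi|^q\dd\mu\lesssim(\tau+J^{1-q})\mu(B(x,r)).
\end{equation}

If $s\leq2$, take $Z=\R$, $q=2$ and $\Phi(A):=\min\{1,|A|^2/\epsilon^2\}$.
The parallelogram law and the concavity of $\min\{1,\cdot\}$ give
\[
\tfrac12\Phi(A+d\psi)+\tfrac12\Phi(A-d\psi)\leq\Phi(A)+|d\psi|^2/\epsilon^2.
\]
By \eqref{eq:capacity}, one of $g=\pm\psi$ satisfies \eqref{eq:goal} when $J$ is large and $\tau$ is small.

If $2<s\leq q_Y$, then by (B1) there is a finite $q\geq s$ such that $\ell_q$ is representable in $Y$.
Let $Z$ be the finitely supported sequences in $\ell_q$.
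Write $A=(A_m)_m$ with $A_m\in\R^n$, and set $\Phi(A):=\min\{1,\epsilon^{-q}\sum_m|A_m|^q\}$.
Choose $m$ with $A_m=0$ and let $g:=\psi e_m$.
Then $\Phi(A+dg)\leq\Phi(A)+\epsilon^{-q}|d\psi|^q$, and \eqref{eq:capacity} again gives \eqref{eq:goal}.
\end{proof}

\subsection{Trivial type}
We first show that slabs have small measure.
\begin{lemma}\label{lemma:slab}
For a.e.\ $x\in X$ and every $\lambda>0$,
\[
\limsup_{r\to0}\sup_{|\xi|=1}\frac{\mu(\{z\in B(x,r)\colon|\langle\xi,\varphi(z)-\varphi(x)\rangle|\leq\lambda r\})}{\mu(B(x,r))}\lesssim\lambda.
\]
\end{lemma}
\begin{proof}
Fix $\xi$ and $\lambda$.
Set $\ell:=\langle\xi,\varphi\rangle$ and $H(x,r):=\{z\in B(x,r)\colon|\ell(z)-\ell(x)|<\lambda r\}$.
Let $E$ be the set of $x$ such that $\mu(H(x,r))>2\Lambda\lambda\mu(B(x,3r))$ for arbitrarily small $r$.
We claim that $\mu(E)=0$.

For such $x$ and $r$, let $\theta\colon X\to[0,1]$ be $1/r$-Lipschitz, equal to $1$ on $B(x,2r)$ and to $0$ outside $B(x,3r)$.
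Let $u$ be $\theta$ times the truncation of $\ell-\ell(x)$ to $[-\lambda r,\lambda r]$.
Then $\Lip(\ell-u;\cdot)\leq\Lip(\ell;\cdot)+\lambda$ everywhere.
On $H(x,r)$ we have $\Lip(\ell-u;\cdot)=0$, whereas $\Lip(\ell;\cdot)\geq1/\Lambda$ a.e.
Hence
\[
\int_{B(x,3r)}\Lip(\ell-u;\cdot)\dd\mu\leq\int_{B(x,3r)}\Lip(\ell;\cdot)\dd\mu-\lambda\mu(B(x,3r)).
\]
Summing over finite disjoint families of such balls given by the Vitali theorem, we obtain uniformly Lipschitz functions $\ell_j\to\ell$ with $\int\Lip(\ell_j;\cdot)\dd\mu\leq\int\Lip(\ell;\cdot)\dd\mu-\lambda\mu(E)/2$.
The claim follows from Lemma \ref{lemma:LDS}(iii).

Apply the claim to rational $\lambda$ and to a countable dense set of $\xi$.
In $B(x,r)$, a slab of half-width $\lambda r$ in any direction lies in an open slab of half-width $3\lambda r$ in one of finitely many of these directions.
This proves the lemma.
\end{proof}
\begin{proof}[Proof of Theorem \ref{thm:rigidity}(ii)]
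Remove from $X_0$ the null set where Lemma \ref{lemma:slab} fails.
Let $Z$ be the dyadic step functions in $L^1[0,1]$, which are representable in $Y$ by (B1).
We identify $A\in L(\R^n,Z)$ with a step function $[0,1]\to\R^n$.
The norm $\|A\|_*:=\int_0^1|A(t)|\dd t$ satisfies $\|A\|\leq\|A\|_*\leq n\|A\|$.
Set
\[
\Phi(A):=\min\{1,|3\|A\|_*/\epsilon-2|\}.
\]

Suppose that $\Phi(A)<1$, so that $a:=\|A\|_*\in(\epsilon/3,\epsilon)$.
Write $A(t)=a\,w(t)\xi(t)$, where $w\geq0$ and $\xi$ are step functions with $\int w=1$ and $|\xi(t)|=1$.
Let $\sigma$ be a Rademacher function of a finer level than $w$ and $\xi$.
With $\psi$ given by the logarithmic choice, define
\[
\psi_\xi:=\min\big\{\psi,\ (2r-a|\langle\xi,\varphi-\varphi(x)\rangle|)^+\big\},\qquad
g(z)(t):=\sigma(t)w(t)\psi_{\xi(t)}(z).
\]
Each $\psi_\xi$ is $1$-Lipschitz, lies between $0$ and $\psi$, and equals $\psi$ on $B(x,r)$.
So $g$ is as required before \eqref{eq:goal}.

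Let $H_\xi:=\{z\colon a|\langle\xi,\varphi(z)-\varphi(x)\rangle|<2r\}$.
At a.e.\ point, either $d\psi_\xi\in\{0,\pm a\xi\}$, or the point is in $H_\xi$ and $d\psi_\xi=d\psi$.
The quantity $\frac12|a\xi+d\psi_\xi|+\frac12|a\xi-d\psi_\xi|$ equals $a$ in the first case.
In the second, it lies between $a$ and $(a^2+|d\psi|^2)^{1/2}$.
Therefore
\[
0\leq\|A+dg\|_*-a\leq\frac1{2a}\int_0^1w(t)\mathbf 1_{H_{\xi(t)}}|d\psi|^2\dd t.
\]
By Lemma \ref{lemma:slab}, for small $r$ and $1\leq j\leq J$,
\[
\mu(H_\xi\cap B(x,2^jr))\lesssim\epsilon^{-1}2^{j(s-1)}\mu(B(x,r)).
\]
Since $s\leq3$, \eqref{eq:log} shows that the left-hand side of \eqref{eq:goal} is at most a constant times
\[
\epsilon^{-2}\Big(\tau+\epsilon^{-1}J^{-2}\sum_{j=1}^J2^{j(s-3)}\Big)\mu(B(x,r))\leq\epsilon^{-2}\Big(\tau+\frac1{\epsilon J}\Big)\mu(B(x,r)).
\]
Thus \eqref{eq:goal} holds for $J$ large and $\tau$ small.
\end{proof}

\subsection{Analytic dimension 1}
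The following is a standard consequence of (B2).
\begin{lemma}\label{lemma:martingale}
Suppose that $Y$ has no $q$-uniformly convex renorming, where $q\geq2$, and let $0<p<q$.
Then, for arbitrarily small $t>0$, there is a finite dyadic martingale in the unit ball of $Y$ whose expected number of differences of norm at least $t$ exceeds $t^{-p}$.
\end{lemma}
\begin{proof}
Otherwise, summing over dyadic values of $t$, the differences $d_k$ of every dyadic martingale in the unit ball satisfy $\E\sum_k\|d_k\|^q\lesssim1$.
Let $(f_k)$ be any finite dyadic martingale with $f_0=0$, and set $f^*:=\max_k\|f_k\|$.
As $\|d_{k+1}\|$ is known at time $k$,
\[
T_j:=\inf\{k\colon\|f_k\|>2^j\text{ or }\|d_{k+1}\|>2^j\},\qquad j\in\Z,
\]
are stopping times.
Up to time $T_j$ we have $\|f_k\|\leq2^{j+1}$.
Conditioning at time $T_{j-1}$ gives
\[
\E\sum_{T_{j-1}<k\leq T_j}\|d_k\|^q\lesssim2^{jq}\,\mathbb P(T_{j-1}<\infty)\leq2^{jq}\,\mathbb P(f^*>2^{j-2}).
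\]
Summing over $j$ and applying Doob's inequality, we contradict (B2).
\end{proof}
\begin{proof}[Proof of Theorem \ref{thm:rigidity}(iii)]
Here $n=1$, and we take $Z=Y=L(\R,Y)$.
Fix $p\in(s,q)$ and $\epsilon<1/2$.
Take a martingale from Lemma \ref{lemma:martingale}, for a small $t$ to be chosen, and multiply it by $\epsilon/2$.
Its values $A_\nu$ are indexed by the nodes of a binary tree of some depth $m$, with $A_{\nu\pm}=A_\nu\pm y_\nu$.
Call an interior node $\nu$ \emph{large} if $\|y_\nu\|\geq\epsilon t/2$.
Let $N_\nu$ be the expected number of large nodes on a random path from $\nu$ to a leaf.
Passing to a subtree, we may assume that $N:=\max_\nu N_\nu>t^{-p}$ is attained at the root.

Let $\kappa_0:=\epsilon/2m$ and let $|\nu|$ denote the depth of $\nu$.
For all nodes, and for interior nodes and $\xi\in[-1,1]$ respectively, define
\[
P_\nu:=1-\frac{N_\nu}N+\kappa_0(m-|\nu|),\qquad
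P_{\nu,\xi}:=\frac{1+\xi}2P_{\nu+}+\frac{1-\xi}2P_{\nu-}+\kappa_0.
\]
These numbers are non-negative, and $P_\nu$ equals $\epsilon/2$ at the root and $1$ at the leaves.
Moreover, $P_{\nu,0}=P_\nu+1/N$ if $\nu$ is large, and $P_{\nu,0}=P_\nu$ otherwise.
Let $\mathcal S$ be the compact set of all pairs $(A_\nu,P_\nu)$ and $(A_\nu+\xi y_\nu,P_{\nu,\xi})$, and set
\[
\Phi(A):=\min\Big\{1,\ \min_{(A',P)\in\mathcal S}\big(P+2\|A-A'\|/\epsilon\big)\Big\}.
\]
Then $\inf\Phi\leq\epsilon/2$, and $\Phi(A)=1$ for $\|A\|\geq\epsilon$.
Suppose that $\Phi(A)<1$, and let $(A',P)$ attain the minimum.
Note that
\[
\Phi(A+v)-\Phi(A)\leq P'-P\qquad\text{whenever }(A'+v,P')\in\mathcal S.
\]
As $P<1$, one of the following two cases occurs.

Suppose first that $(A',P)=(A_\nu,P_\nu)$ with $\nu$ large.
Use the linear choice with $\lambda=\epsilon t/2$, and let $g:=\pm\psi\,y_\nu/\|y_\nu\|$.
Where $|d\psi|\leq\lambda$, we have $dg=\pm\xi y_\nu$ with $|\xi|\leq1$.
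There, the average over the two signs of $\Phi(A+dg)-\Phi(A)$ is at most $P_{\nu,0}-P_\nu=1/N$.
By \eqref{eq:linear}, for one of the signs the left-hand side of \eqref{eq:goal} is at most a constant times
\[
\big((\epsilon t)^{-s}t^p+\tau/(\epsilon t)\big)\mu(B(x,r)).
\]
Since $p>s$, we obtain \eqref{eq:goal} by choosing $t$ and then $\tau$ small.

Suppose now that $(A',P)=(A_\nu+\xi y_\nu,P_{\nu,\xi})$.
We verify \eqref{eq:potential} directly.
Let $\sigma\colon\R\to[-1,1]$ be $1$-periodic and piecewise affine, with slope $1-\xi$ on a proportion $(1+\xi)/2$ of each period and slope $-1-\xi$ on the rest.
Take a small ball $B'$ centred at $x$ whose bounding sphere is null.
Let $\theta\colon X\to[0,1]$ be Lipschitz, vanish outside $B'$, and equal $1$ on all but a proportion $\kappa_0/4$ of $B'$.
For $\omega\in[0,1]$ and small $\rho>0$, the map
\[
g:=\rho\,\theta\,\sigma(\varphi/\rho+\omega)\,y_\nu
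\]
is $1$-Lipschitz and uniformly small.
For a.e.\ $\omega$, we have $dg=\sigma'(\varphi/\rho+\omega)y_\nu$ a.e.\ on $\{\theta=1\}$.
There, the average over $\omega$ of $\Phi(A+dg)-\Phi(A)$ is at most $-\kappa_0$.
Hence \eqref{eq:potential} holds for $B'$ and some $\omega$, with $\kappa=\kappa_0/2$.
\end{proof}

\section{Laakso squares}\label{sec:squares}
Fix $s>2$ and an integer $M\geq2$ with $M^{1/(s-2)}\geq100$.
Choosing each $N_k$ to be the floor or the ceiling of $M^{1/(s-2)}$, we can arrange that
\[
\delta_k:=(N_1\cdots N_k)^{-1}\qquad\text{satisfies}\qquad\delta_k^{s-2}\sim M^{-k}.
\]
Set $\delta_0:=1$ and $\T^2:=\R^2/\Z^2$.
For $k\geq1$, let $\Gamma_k\subseteq\T^2$ be the union of the lines $\{x_1=t\}$ and $\{x_2=t\}$ with $t\in\delta_k\Z\setminus\delta_{k-1}\Z$.

\begin{defn}
For $(x,a),(y,b)\in\T^2\times[M]^\N$, let $d((x,a),(y,b))$ be the infimal length of curves in $\T^2$ from $x$ to $y$ that meet $\Gamma_k$ for every $k$ with $a_k\neq b_k$.
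The \emph{Laakso square} $(X,d,\mu)$ is the metric quotient of this pseudo-distance, with the image of the product of Lebesgue measure and the uniform measure on $[M]^\N$.
\end{defn}
We call the $a_k$ \emph{digits}, and regard maps on $X$ as functions of $(x,a)$.
The quotient map is injective off the null set where $x\in\bigcup_k\Gamma_k$, and is isometric on each $\T^2\times\{a\}$.
An axis parallel segment of length $2\delta_k$ meets $\Gamma_j$ for every $j\geq k$.
Hence
\begin{equation}\label{eq:upper}
d((x,a),(y,b))\leq|x-y|+4\delta_k\qquad\text{if }a_j=b_j\text{ for }j<k,
\end{equation}
and in particular $X$ is compact.
On the other hand, an open disc of radius $\delta_k/2$ meets $\Gamma_j$ for at most two indices $j\leq k$.
So, in a ball of $X$ of smaller radius, at most two of the first $k$ digits vary.
These two facts and $\delta_k^2M^{-k}\sim\delta_k^s$ show that $X$ is $s$-ADR.

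\begin{lemma}\label{lemma:chart}
If $Y$ has RNP, then $X$ is a $Y$-LDS with the global chart $\varphi(x,a):=(\dist(x_1,\Z),\dist(x_2,\Z))$.
\end{lemma}
\begin{proof}
We have $\Lip(\langle v,\varphi\rangle;\cdot)=|v|$ a.e., so differentials are unique.
Let $f\colon X\to Y$ be $1$-Lipschitz.
By RNP, its derivative $\nabla f$ in the variable $x$ exists a.e.
Let $z_0=(x_0,a)$ be a Lebesgue point of $\nabla f$ near which $\varphi$ is affine in $x$.
Subtracting a linear function of $\varphi$ and rescaling, we may assume that $\fint_{B(z_0,r)}\|\nabla f\|\dd\mu\to0$.
We must show that $\Lip(f;z_0)=0$.

Fix $m\in\N$.
For small $r$, let $k$ be maximal with $\delta_k>4r$, and let $z=(y,b)\in B(z_0,r)$.
Take a curve of length at most $2r$ from $x_0$ to $y$ that meets $\Gamma_j$ whenever $a_j\neq b_j$.
At most $m+2$ of these $j$ satisfy $j\leq k+m$.
Change each of those digits at a point where the curve meets $\Gamma_j$, and straighten the curve between these points.
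This joins $z_0$ to a point within $4\delta_{k+m}$ of $z$ by at most $m+3$ segments $[x',x'']\times\{a'\}\subseteq B(z_0,2r)$.

Average the fundamental theorem of calculus over the translates of such a segment by $[0,\delta_{k+m}]^2$, and over the digits after the first $k+m$.
By \eqref{eq:upper}, we obtain
\[
\|f(x',a')-f(x'',a')\|\leq C\delta_{k+m}+C_m\,r\fint_{B(z_0,Cr)}\|\nabla f\|\dd\mu.
\]
Hence $\Lip(f;z_0)\lesssim(m+3)100^{-m}$ for every $m$.
\end{proof}

For $k\geq1$, let $\calJ_k$ consist of the sets
\[
S=\{(x_S,(a,1,1,1,\dots)),\ (x_S,(a,2,1,1,\dots))\},
\]
where $a\in[M]^{k-1}$ and $x_S\in\delta_{k-1}\Z^2+\tfrac{41}2\delta_k(1,1)$.
The chart $\varphi$ is constant on each of them.
\begin{lemma}\label{lemma:shortcuts}
The families $\calJ_k$ are shortcuts, with $b=20$.
\end{lemma}
\begin{proof}
Let $S=\{z,w\}\in\calJ_k$.
The point $x_S$ is the centre of an open square of side $\delta_k$ which misses $\Gamma_1,\dots,\Gamma_k$ and has boundary in $\Gamma_k$.
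So $d(z,w)=\delta_k$.
By \eqref{eq:upper}, every point is within $6\delta_{k-1}\lesssim\delta_k$ of $\bigcup\calJ_k$.

Both coordinates of $x_S$ are at distance at least $20\delta_k$ from $\frac12\delta_{k-1}\Z$.
Thus $x_S$ is at least $20\delta_k$ from $\Gamma_j$ for $j<k$, and from $x_{S'}$ for every $S'\in\calJ_i$ with $i<k$.
Two members of $\calJ_k$ either have base points at least $\delta_{k-1}$ apart, or differ in a digit $j<k$.
This gives the separation condition.

Finally, let $d(z',S)\geq20\delta_k$.
Any curve in the definition of $d(z,z')$ meets $\Gamma_k$.
Indeed, otherwise it stays in the above square, so that $z$ and $z'$ share their first $k$ digits and $d(z,z')\leq2\delta_k$ by \eqref{eq:upper}.
The curve is therefore admissible for $d(w,z')$ too.
By symmetry $d(z,z')=d(w,z')$, and the last condition follows from the triangle inequality.
\end{proof}

\section{Quantitative differentiation on Laakso squares}\label{sec:quantitative}
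We keep the notation of Section \ref{sec:squares}.
The main result of this section is the following.
\begin{thm}\label{thm:collapse}
Suppose that either $2<q<s$ and $Y$ is $q$-uniformly convex, or $3<q<s$ and $Y$ is a Banach lattice in which $\|x+y\|^q\geq\|x\|^q+\|y\|^q$ for $x,y\geq0$.
Then every Lipschitz $f\colon X\to Y$ satisfies
\[
\sum_{S\in\calJ}(\diam f(S))^s\lesssim\LIP(f)^s.
\]
\end{thm}
As in \cite{Sch,BW}, the proof charges the oscillation of $f$ to the increments of a bounded energy.
We use averages in place of harmonic approximations.
For $v=(v_1,v_2)\in Y^2$, set
\[
H(v):=\|v_1\|^q+\|v_2\|^q\qquad\text{or}\qquad H(v):=\big\||v|\big\|^q
\]
in the first and second case, respectively.
Here $|v|:=(v_1^2+v_2^2)^{1/2}\in Y$ is given by the lattice functional calculus.
In both cases $H$ is convex.
Implicit constants may depend on $X$, $Y$ and $q$.

\subsection{Two functions on a rectangle}
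Let $P$ be an axis parallel rectangle with $[-1,2]^2\subseteq P\subseteq[-2,3]^2$.
\begin{lemma}\label{lemma:scalar}
Let $u_1,u_2\in C^1(P;\R)$, let $\nu\in\R^2$ be a unit vector, and set
\[
w:=u_1-u_2,\qquad e:=\sum_{i=1}^2\int_P\big(|\nabla u_i|-\langle\nu,\nabla u_i\rangle\big).
\]
Then, for every disc $B$ of radius $\lambda\leq1$ centred in $[0,1]^2$,
\[
\Big|\fint_Bw\Big|\lesssim\lambda\fint_B(|\nabla u_1|+|\nabla u_2|)+\lambda^{-2}e+\lambda^{-1}\int_{\partial P}|w|.
\]
\end{lemma}
\begin{proof}
Let $c_i:=\fint_Bu_i$, and assume that $h:=c_1-c_2>0$.
Let $\tilde u_i$ be the truncation of $u_i-c_2$ to $[0,h]$, and set $\tilde w:=\tilde u_1-\tilde u_2$.
Then $|\tilde w|\leq|w|$ and $\int_P(|\nabla\tilde u_i|-\langle\nu,\nabla\tilde u_i\rangle)\leq e$.
By the divergence theorem, $\int_P\langle\nu,\nabla\tilde u_i\rangle\leq20h$, and so $\int_P|\nabla\tilde u_i|\leq e+20h$.
Every $v\in\R^2$ satisfies $\langle\nu^\perp,v\rangle^2\leq2|v|(|v|-\langle\nu,v\rangle)$.
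By the Cauchy-Schwarz inequality, it follows that
\[
\int_P|\langle\nu^\perp,\nabla\tilde u_i\rangle|\lesssim e+\sqrt{eh}.
\]
Integrating along the lines parallel to $\nu^\perp$, from $B$ to $\partial P$, gives
\[
\fint_B|\tilde w|\lesssim\lambda^{-1}\Big(e+\sqrt{eh}+\int_{\partial P}|w|\Big).
\]
On the other hand, $|\tilde w-h|\leq|u_1-c_1|+|u_2-c_2|$.
So the Poincar\'e inequality gives $h\leq\fint_B|\tilde w|+C\lambda\fint_B(|\nabla u_1|+|\nabla u_2|)$.
We conclude using $C\lambda^{-1}\sqrt{eh}\leq h/2+C^2\lambda^{-2}e/2$.
\end{proof}

\begin{lemma}\label{lemma:local}
Let $\Omega\supseteq P$ be a square of side at most $\max_kN_k$, and let $u_1,\dots,u_M\colon\Omega\to Y$ be $C^1$ and $1$-Lipschitz.
Regard $\nabla u=\nabla u_i(x)$ as a random variable on $\Omega\times[M]$, with the uniform distribution, and set
\[
\Delta:=\E H(\nabla u)-H(\E\nabla u).
\]
Let $w:=u_i-u_{i'}$ for some $i,i'$, and let $0<\epsilon\leq1$.
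If $\|w\|\leq6\epsilon^2$ on $\partial P$, then $\|w\|\lesssim\Delta^{1/q}+\epsilon$ on $[0,1]^2$.
\end{lemma}
\begin{proof}
Suppose first that $Y$ is $q$-uniformly convex.
Apply \eqref{eq:UC} to each component of $\nabla u$ and its mean, and take expectations.
With Jensen's inequality, this gives $\E H(\nabla u-\E\nabla u)\lesssim\Delta$.
Hence $\int_PH(\nabla w)\lesssim\Delta$.
As $q>2$, Morrey's inequality shows that the oscillation of $w$ on $P$ is $\lesssim\Delta^{1/q}$.

Now let $Y$ be a lattice.
By approximation in $C^1$, and at the cost of doubling the bounds in the hypotheses, we may assume that the $u_i$ are polynomials.
Their coefficients lie in a principal ideal of $Y$, which by Kakutani's theorem is lattice isomorphic to a space of continuous functions.
We may therefore verify lattice inequalities pointwise.
Set
\[
V:=|\E\nabla u|,\qquad e:=\E|\nabla u|-V\geq0.
\]
By the hypothesis on $Y$ and Jensen's inequality, $\|e\|^q\leq\|V+e\|^q-\|V\|^q\leq\Delta$.

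Let $\ell:=q\|V\|^{q-1}y^*$, where $y^*$ is a positive norming functional for $V$.
The function $D(y):=\|y\|^q-\|V\|^q-\ell(y-V)$ is convex and non-negative, and
\begin{equation}\label{eq:Bregman}
\Delta=\E D(|\nabla u|)+\ell(e).
\end{equation}
Moreover, for $0\leq y\leq y'$,
\begin{equation}\label{eq:below}
\|y\|^q\leq\|y'\|^q-\|y'-y\|^q=D(y')-D(y'-y)+\ell(y)\leq D(y')+\ell(y).
\end{equation}
Fix $x\in[0,1]^2$.
For $j\geq0$, let $m_j\in Y$ be the mean of $|\nabla u|$ over $B(x,2^{-j})\times[M]$.
Then $\|m_j\|\lesssim1$ and, by \eqref{eq:Bregman} and Jensen's inequality, $D(m_j)\lesssim4^j\Delta$.

We apply Lemma \ref{lemma:scalar} pointwise, with $\nu$ chosen so that $\langle\nu,\E\nabla u\rangle=V$.
We also compare $w(x)$ with its means over the discs $B(x,2^{-l})$ by the Poincar\'e inequality.
This gives, for a constant $C$,
\[
|w(x)|\leq S_j+C4^je+C2^j\int_{\partial P}|w|,\qquad S_j:=C\sum_{l\geq j}2^{-l}m_l.
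\]
Choose $J\geq0$ with $2^{-J}\sim\epsilon$, and set $z:=\big(|w(x)|-C2^J\int_{\partial P}|w|\big)^+$.
Then $\|w(x)\|\leq\|z\|+O(\epsilon)$.
The elements $z_j:=z\wedge S_j$ decrease with $j$, and
\[
0\leq z-z_j\leq C4^je,\qquad 0\leq j\leq J.
\]
In particular $\|z-z_0\|\lesssim\Delta^{1/q}$, while $\|z_J\|\leq\|S_J\|\lesssim\epsilon$.

For $0\leq j<J$, set $y_j:=C^{-1}2^j(z_j-z_{j+1})\geq0$.
Since $z_j-z_{j+1}$ is at most $S_j-S_{j+1}$ and at most $z-z_{j+1}$, we have
\[
y_j\leq m_j\qquad\text{and}\qquad y_j\leq4\cdot8^je.
\]
By \eqref{eq:below} and \eqref{eq:Bregman}, $\|y_j\|^q\leq D(m_j)+4\cdot8^j\ell(e)\lesssim8^j\Delta$.
Thus
\[
\|z_j-z_{j+1}\|\lesssim2^{-j(1-3/q)}\Delta^{1/q}.
\]
As $q>3$, summing over $j$ concludes the proof.
\end{proof}

\subsection{Summation over scales}
Let $f\colon X\to Y$ be $1$-Lipschitz.
Let $f_k(x,a)$ be its average over all digits after the first $k$.
Then $f_k$ is $1$-Lipschitz in $x$, and $f_k\to f$ uniformly by \eqref{eq:upper}.
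For $x\in\Gamma_k$, the value $f_k(x,a)$ does not depend on $a_k$.

Let $\calQ_k$ be the set of pairs $Q=(R,a)$, where $R$ is a closed square of the grid $\delta_k\Z^2$ and $a\in[M]^{k-1}$.
For such a pair, set
\[
\beta_Q:=\delta_k^{-1}\sup\{\|f_k(x,a,i)-f_k(x,a,i')\|\colon x\in R,\ i,i'\in[M]\}\leq4.
\]
\begin{lemma}\label{lemma:carleson}
For every $p>q$, we have $\sum_{k\geq1}\sum_{Q\in\calQ_k}\beta_Q^p\delta_k^s\lesssim_p1$.
\end{lemma}
\begin{proof}
Let $\sigma_k$ be the uniform probability measure on $[0,\delta_k]^2$.
The infinite convolution $\rho_k:=\sigma_k*\sigma_{k+1}*\cdots$ is supported in $[0,2\delta_k]^2$.
Convolutions are taken in $x$, and convolution with $\rho_k$ makes a Lipschitz map $C^1$.
Let $\calE(u)$ be the integral of $H(\nabla u)$ over $\T^2\times[M]^\N$.
By Jensen's inequality, $\calE$ does not increase under convolution with a probability measure or under averaging over digits.
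Hence $\calE_k:=\calE(f_k*\rho_k)$ is non-decreasing in $k$, and it is bounded by $2^q$.

Fix $k,m\geq1$ and set $u:=f_k*\rho_{k+m}$.
For $x\in\T^2$ and $a\in[M]^{k-1}$, let $\Delta(x,a)$ be the quantity of Lemma \ref{lemma:local} for the maps $u(\cdot,a,i)$ on the square $x-[0,\delta_{k-1}]^2$.
The mean of their gradients is $\nabla(f_{k-1}*\sigma_{k-1}*\rho_{k+m})(x,a)$.
The mean of $\Delta(x,a)$ over $x$ and $a$ is therefore
\begin{equation}\label{eq:increment}
\calE(u)-\calE(f_{k-1}*\sigma_{k-1}*\rho_{k+m})\leq\calE_{k+m}-\calE_{k-1}.
\end{equation}

Let $Q=(R,a)\in\calQ_k$, and let $\Delta_Q$ be the infimum of $\Delta(x,a)$ over $x\in R+10\delta_k(1,1)$.
Since $\delta_k^2M^{1-k}\sim\delta_k^s$, summing \eqref{eq:increment} over $k$ gives
\begin{equation}\label{eq:total}
\sum_k\sum_{Q\in\calQ_k}\Delta_Q\delta_k^s\lesssim m.
\end{equation}
Rescale the domain and the target by $\delta_k^{-1}$, and translate so that $R=[0,1]^2$.
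There is a rectangle $P$ as above with $\partial P\subseteq\Gamma_k$.
It lies in $x-[0,N_k]^2$ for every $x\in[10,11]^2$.
In these units $\|u-f_k\|\leq3\cdot100^{-m}$.
So Lemma \ref{lemma:local} applies with $\epsilon=10^{-m}$, and gives
\[
\beta_Q\leq C_1(\Delta_Q^{1/q}+10^{-m}).
\]
By \eqref{eq:total}, the sum of $\beta_Q^q\delta_k^s$ over all $k$ and $Q$ with $\beta_Q\geq2C_110^{-m}$ is $\lesssim m$.
Grouping the $Q$ by the size of $\beta_Q$, the sum in the statement is $\lesssim\sum_mm\,10^{-m(p-q)}<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:collapse}]
Assume that $\LIP(f)=1$ and fix $p\in(q,s)$.
Let $S=\{z,z'\}\in\calJ_k$, with the representatives used in its definition.
For $j\geq k$, choose $Q_j,Q_j'\in\calQ_j$ whose square contains $x_S$ and whose digits are the first $j-1$ digits of $z$ and $z'$, respectively.
Set
\[
t:=\|f(z)-f(z')\|,\qquad\Sigma_S:=\sum_{j\geq k}(\beta_{Q_j}^p+\beta_{Q_j'}^p)\delta_j^s.
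\]
Since $f_{k-1}(z)=f_{k-1}(z')$, telescoping gives $t\leq\sum_{j\geq k}(\beta_{Q_j}+\beta_{Q_j'})\delta_j$.
If $t>0$, the terms with $\delta_j<t/32$ contribute at most $t/2$.
Each remaining term is at most $2\Sigma_S^{1/p}\delta_j^{1-s/p}$.
As $p<s$, it follows that $t\lesssim\Sigma_S^{1/p}t^{1-s/p}$, that is, $t^s\lesssim\Sigma_S$.

By \eqref{eq:upper}, each $Q\in\calQ_j$ determines a subset of $X$ of diameter at most $6\delta_j$.
Distinct shortcuts in $\calJ_1\cup\dots\cup\calJ_j$ are at least $20\delta_j$ apart.
So each $Q$ appears in $\Sigma_S$ for at most one $S$, and Lemma \ref{lemma:carleson} concludes the proof.
\end{proof}

\section{Shortcut Laakso squares}\label{sec:proofs}
We now combine the previous sections.
\begin{proof}[Proof of Theorem \ref{thm:existence}]
Let $X$ be the $s$-ADR Laakso square and set $\eta_k:=k^{-1/s}$.
By Lemma \ref{lemma:shortcuts} and Theorem \ref{thm:BW}, $(X,d_\eta,\mu)$ is compact, $s$-ADR and purely PI unrectifiable.

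In case (i), $Y$ is reflexive and so has RNP, and we may increase $q$ so that $2<q<s$.
In case (ii), we may increase $q$ and renorm the ambient lattice by (B4), so that $3<q<s$ and \eqref{eq:monotone} holds.
In either case, Lemma \ref{lemma:chart} and Theorem \ref{thm:collapse} verify the remaining hypotheses of Theorem \ref{thm:BW}.
Thus $(X,d_\eta,\mu)$ is a $Y$-LDS with the chart $\varphi\colon X\to\R^2$.
\end{proof}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Clearly (ii) implies (i).
Assume (i).
By Lemma \ref{lemma:LDS}(i) and Theorem \ref{thm:connected}, $Y$ has RNP.
An $s$-ADR measure has growth at most $s$, so $s>s(Y)$ by Theorem \ref{thm:rigidity}(i) and (ii).

Assume (iii).
If $Y$ is a UMD space or a lattice of non-trivial type, then Theorem \ref{thm:existence}(i) applies by (B3).
Otherwise $Y$ is a lattice and $s>\max(3,q_Y)$, so Theorem \ref{thm:existence}(ii) applies.
The space obtained depends only on $s$.
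\end{proof}
\begin{proof}[Proof of Corollary \ref{corol:l1}]
By Dvoretzky's theorem, $\ell_2$ is representable in $\ell_1$.
The first statement thus follows from Proposition \ref{prop:lp}.
The second is Theorem \ref{thm:main} with $Y=\ell_1$ and $s>3$.
\end{proof}

\section{A target of cotype 2}\label{sec:cotype}
The goal of this section is to prove Theorem \ref{thm:cotype}.
We construct a space of cotype $2$ containing a bounded tree of operators that branches in every direction.
Let $T$ be the set of finite, possibly empty, sequences $t=(\xi_1,\dots,\xi_k)$ of unit vectors of $\ell_2$.
Write $t|_j$ for the initial segment of length $j$.
\begin{prop}\label{prop:tree}
There are a normed space $Z$ of cotype $2$ and vectors $(y_t)_{t\in T}\subseteq Z$, with $\inf_t\|y_t\|>0$, such that the operators
\[
A_t\colon\ell_2\to Z,\qquad A_tv:=\sum_{j=1}^k\langle\xi_j,v\rangle\,y_{t|_{j-1}},
\]
have norm at most $1$.
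\end{prop}
The cotype estimate is proved by truncating and then iterating on the error.
This scheme is familiar from Bourgain's theorem that $L^1/H^1$ has cotype $2$ \cite{Bo}; see \cite{DKOS} for a recent result of this kind for martingales.
\begin{proof}
Let $E$ be James's non-reflexive space of type $2$ \cite{Ja}.
As $E$ is not reflexive, there are a bounded basic sequence $(x_j)\subseteq E$ and a functional $x^*$ of norm $1$ with $x^*(x_j)=1$ for all $j$ \cite{Pe}.
The space $F:=\ell_2(E)$ has type $2$, so the Rademacher projection is bounded on $L^2(F)$ \cite{Pi2}.
For $g\colon T\to\R$ and $t=(\xi_1,\dots,\xi_k)$, set
\[
S_tg:=\sum_{j=1}^kg(t|_{j-1})\,\xi_j\otimes x_j\in F,\qquad\|g\|:=\sup_{t\in T}\|S_tg\|.
\]
Since $(x_j)$ is basic, there is $C_1\geq1$ such that
\begin{equation}\label{eq:basic}
\|S_{t'}g\|+|g(t')|\leq C_1\|S_tg\|\qquad\text{for every proper initial segment $t'$ of $t$}.
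\end{equation}
Let $Z$ be the vector space with basis $(y_t)$.
Set $\langle y_t,g\rangle:=g(t)$ and $\|z\|:=\sup_{\|g\|\leq1}\langle z,g\rangle$, which is finite by \eqref{eq:basic}.
Testing with indicators of single points shows that this is a norm and that $\|y_t\|\geq1/\sup_j\|x_j\|$.
Also, $\langle A_tv,g\rangle=(v\otimes x^*)(S_tg)$, and so $\|A_t\|\leq1$.

It remains to prove that $Z$ has cotype $2$.
Let $\varepsilon_1,\dots,\varepsilon_m$ be independent random signs.
For $\mathbf g=(g_1,\dots,g_m)$, set
\[
G:=\sum_i\varepsilon_ig_i,\qquad[\mathbf g]:=\sup_{t\in T}\big(\E\|S_tG\|^2\big)^{1/2}.
\]
We claim that, if $[\mathbf g]\leq1$, there is a function $h\colon T\to\R$, depending on the signs, with $\|h\|\lesssim1$ for all signs, such that $g_i':=g_i-\E(\varepsilon_ih)$ satisfy $[\mathbf g']\leq1/2$.

For $\lambda>0$, call $t\in T$ \emph{bad} if $\|S_tG\|>\lambda$ or $|G(t)|>\lambda$.
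Set $h(t):=0$ if some initial segment of $t$, possibly $t$ itself, is bad, and $h(t):=G(t)$ otherwise.
Fix $t$, and let $t'$ be its shortest bad initial segment, or $t':=t$ if there is none.
Then $S_th=S_{t'}G$.
No proper initial segment of $t'$ is bad, so $\|S_th\|\leq\lambda(1+\sup_j\|x_j\|)$.
If $t'\neq t$, then $C_1\|S_tG\|>\lambda$ by \eqref{eq:basic}.
Hence, in all cases,
\[
\|S_t(G-h)\|\leq C_1(1+C_1)\lambda^{-1}\|S_tG\|^2.
\]
By Kahane's inequality, $S_t(G-h)$ has norm $\lesssim1/\lambda$ in $L^2(F)$.
Its Rademacher projection is $\sum_i\varepsilon_iS_tg_i'$.
The claim follows by taking $\lambda$ large, independently of $m$.

We apply the claim repeatedly and sum the resulting geometric series.
By \eqref{eq:basic} the errors tend to $0$ pointwise, so we obtain $h$ with $\E(\varepsilon_ih)=g_i$ and
\[
\|h\|\lesssim[\mathbf g]\lesssim\Big(\sum_i\|g_i\|^2\Big)^{1/2},
\]
where we used that $F$ has type $2$.
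For $z_1,\dots,z_m\in Z$ it follows that
\[
\sum_i\langle z_i,g_i\rangle=\E\Big\langle\sum_i\varepsilon_iz_i,h\Big\rangle\lesssim\Big(\sum_i\|g_i\|^2\Big)^{1/2}\,\E\Big\|\sum_i\varepsilon_iz_i\Big\|.
\]
Taking the supremum over $\mathbf g$ shows that $Z$ has cotype $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cotype}]
Choose a sequence of finite dimensional subspaces of $Z$ such that every finite dimensional subspace of $Z$ is $2$-isomorphic to one of them.
Their $\ell_2$-sum $Y$ is reflexive and has cotype $2$, and $Z$ is representable in $Y$.
It suffices to construct potentials for $Z$ when $X$ is reduced, with any exponent $s$, and is not PI rectifiable.

Regard $\R^n$ as a subspace of $\ell_2$, and set
\[
\mathcal T:=\{\tfrac\epsilon2A_t|_{\R^n}\colon t\in T\},\qquad\Phi(A):=\min\{1,2\dist(A,\mathcal T)/\epsilon\}.
\]
Then $\Phi(0)=0$, and $\Phi(A)=1$ for $\|A\|\geq\epsilon$.
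Every $\xi\in\R^n$ with $|\xi|\leq1$ is the orthogonal projection of a unit vector of $\ell_2$.
Hence $\frac\epsilon2(A_t|_{\R^n}+\langle\xi,\cdot\rangle y_t)\in\mathcal T$ for all such $\xi$ and all $t$.

Given $A$ and $\tau>0$, choose $t$ with $\|A-\frac\epsilon2A_t|_{\R^n}\|\leq\dist(A,\mathcal T)+\tau\epsilon/2$.
Let $\psi$ be given by the linear choice, with $\lambda:=\frac\epsilon2\inf_{t'}\|y_{t'}\|$, and set $g:=\psi\,y_t/\|y_t\|$.
Where $|d\psi|\leq\lambda$, we have $\Phi(A+dg)\leq\Phi(A)+\tau$.
By \eqref{eq:linear}, the left-hand side of \eqref{eq:goal} is at most $\tau(2\Lambda R^s+\Lambda/\lambda)\mu(B(x,r))$ for small $r$.
So \eqref{eq:goal} holds for small $\tau$, and Proposition \ref{prop:potential} concludes the proof.
\end{proof}

\end{document}
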